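\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\A}{\mathscr A}
\newcommand{\B}{\mathscr B}
\newcommand{\E}{\mathscr E}
\newcommand{\s}{\mathrm{S}}
\newcommand{\bigL}{\mathrm{L}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

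\begin{document}

\title{Rigidity and instability of Einstein 4-manifolds\\ beyond negative chiral curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fine, Krasnov and Singer proved that a compact Einstein 4-manifold is locally rigid when its self-dual curvature operator $R_+$ is negative definite, and Artacho showed that it is then strictly stable. We obtain both conclusions for a class of metrics in which $R_+$ may be indefinite. If $R_+$ has negative trace and eigenvalues $\lambda_1\leq\lambda_2\leq\lambda_3$, it is enough that $\lambda_3\leq\theta|\lambda_2|$, where $\theta>0$ is inversely proportional to a bound for the anti-self-dual curvature. The only exceptions are K\"ahler, up to a double cover. We then show that some hypothesis is needed for stability, by disproving the conjecture that compact Einstein manifolds of negative scalar curvature are stable. The counterexamples are 4-manifolds carrying two locally rigid Einstein metrics with the same Einstein constant and different volumes.
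\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

Let $(M,g)$ be a connected oriented Einstein 4-manifold with
\[
\Ric(g)=\Lambda g,\qquad \Lambda<0 .
\]
Deformations of $g$ are governed by the \emph{Einstein operator} $L=\frac12\nabla^*\nabla-\mathring R$ on symmetric 2-tensors, where $\mathring R$ is the usual action of the curvature, with $\mathring Rg=\Ric$. We write $Q(h)=\int_M\langle Lh,h\rangle$, and call $h$ a \emph{TT tensor} if its trace and divergence vanish. On TT tensors, $-Q$ is the Hessian of the Einstein--Hilbert action.

\begin{definition}
Suppose that $M$ is compact.
\begin{enumerate}
\item $g$ is \emph{locally rigid} if the kernel of the linearisation $D_g$ of $g\mapsto\Ric(g)-\Lambda g$ consists only of Lie derivatives of $g$.
\item $g$ is \emph{strictly stable} if $Q$ is positive definite on TT tensors, \emph{semistable} if it is non-negative on them, and \emph{unstable} if it is not semistable.
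\end{enumerate}
\end{definition}

The curvature operator of $g$ preserves the splitting $\Lambda^2=\Lambda^+\oplus\Lambda^-$. Its two blocks are $R_\pm=W_\pm+\frac\Lambda3\Id$, where $W_\pm$ are the halves of the Weyl tensor. Let $\lambda_1\leq\lambda_2\leq\lambda_3$ be the eigenvalues of $R_+$, and put
\[
K=1+\frac{\sup_M|W_-|}{|\Lambda|}.
\]
Our first result is the following. Reversing the orientation gives the same statement for $R_-$.

\begin{theorem}\label{rigidity}
There is an absolute constant $c>0$ with the following property. Let $(M,g)$ be a compact oriented Einstein 4-manifold with $\Lambda<0$, such that at every point
\begin{equation}\label{hypothesis}
\lambda_3\leq\frac cK\,|\lambda_2| .
\end{equation}
Then either $g$ is strictly stable and locally rigid, or $g$ is semistable and becomes K\"ahler on a cover of degree at most two. In both cases, every trace-free $h$ satisfies
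\begin{equation}\label{gap}
Q(h)\geq\frac cK\int_M|\lambda_2|\,|h|^2 .
\end{equation}
\end{theorem}

The K\"ahler alternative cannot be omitted: a product of two hyperbolic surfaces has $\lambda_2=\lambda_3=0$ and is not rigid. Note also that \eqref{hypothesis} holds whenever $R_+\leq0$, whatever the size of $W_-$.

The closest earlier result is a chiral counterpart of Koiso's rigidity theorem for negative sectional curvature \cite{Koiso}.

\begin{theorem}[Fine--Krasnov--Singer \cite{FKS}, Artacho \cite{Artacho}]\label{old}
A compact oriented Einstein 4-manifold with $R_+<0$ is locally rigid and strictly stable.
\end{theorem}

Rigidity is proved in \cite{FKS} and stability in \cite{Artacho}. Theorem~\ref{rigidity} contains Theorem~\ref{old}, since in its K\"ahler alternative $R_+$ has a kernel. It also applies to metrics for which $R_+$ and $R_-$ both have positive eigenvalues, and we will see that such metrics exist.

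One would like to do without a curvature hypothesis altogether. Indeed, it has been conjectured that all compact Einstein manifolds of non-positive scalar curvature are stable; see the survey of Schwahn and Semmelmann \cite[\S2.6]{SS}. Our second result disproves this, even for semistability.

\begin{theorem}\label{examples}
There is a compact oriented 4-manifold $M$ with two Einstein metrics $g_\s$ and $g_\bigL$, both with $\Lambda=-3$ and both locally rigid, such that
\[
g_\s\text{ is unstable}\qquad\text{and}\qquad\vol(M,g_\s)>\vol(M,g_\bigL).
\]
Given $\varepsilon>0$, one can arrange in addition for either one of the following to hold.
\begin{enumerate}
\item $g_\bigL$ satisfies \eqref{hypothesis} and $R_\pm<\varepsilon$, while both $R_+$ and $R_-$ have a positive eigenvalue at some point.
\item $g_\s$ satisfies $\lambda_3\leq(1+\varepsilon)|\lambda_2|$, its curvature is bounded by an absolute constant, and $\|g_\s-g_\bigL\|_{C^2}<\varepsilon$.
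\end{enumerate}
\end{theorem}

Part~1 shows that Theorem~\ref{rigidity} covers metrics which Theorem~\ref{old} does not, in either orientation. It also shows that the conclusion of Theorem~\ref{rigidity} cannot be strengthened from local to global rigidity. Part~2 shows that stability fails if $c/K$ is replaced by any constant greater than~$1$.

\subsection{Outline of the proofs}

A formula of Biquard and Rollin \cite{BR} writes $Q(h)$ as $\|\diff_Ah\|^2-\int\langle R_+h,h\rangle$, where $h$ is regarded as an anti-self-dual 2-form with values in $\Lambda^+$. This already implies Theorem~\ref{old}. To go further we show that the two terms cannot both be very small. If they were, then at the scale of the curvature $h$ would be close to $\Omega\otimes e$, where $e$ is the eigenvector of $\lambda_3$. Smallness of $\diff_Ah$ forces $\nabla e$ to be small. The elliptic equation for $R_+$ then makes $\lambda_3$ strictly superharmonic, so that it cannot stay close to zero. Since $R_+$ may be arbitrarily near the K\"ahler value $\diag(\Lambda,0,0)$, the argument needs a gradient estimate $|\nabla R_+|\leq C|\lambda_2|$, with $C$ independent of $W_-$.

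For Theorem~\ref{examples}, we take a hyperbolic 4-manifold containing a very wide tube $S^1\times B^3$ about a closed geodesic. We replace the tube by $D^2\times S^2$, carrying an AdS--Schwarzschild metric. As Hawking and Page observed \cite{HP}, two such metrics have the same behaviour at infinity: a small black hole and a large one. Both gluings can be perturbed to Einstein metrics, and the first inherits a negative mode from the small black hole.

The gluing follows the pattern of Anderson's and Bamler's Dehn fillings \cite{Anderson,Bamler} and of Fine and Premoselli's branched covers \cite{FP}; see also \cite{HJ} for perturbing metrics whose Einstein error is small in an integral norm. The hyperbolic manifolds come from the doubling construction of Agol \cite{Agol} and Belolipetsky--Thomson \cite{BT}. We rely on the non-degeneracy of the black holes, due to Chru\'sciel, Delay and Klinger \cite{CDK}. The negative mode was found numerically by Prestidge \cite{Prestidge}; we prove its existence with an explicit test tensor.

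In \S\ref{operator} we collect facts about $L$. Theorem~\ref{rigidity} is proved in \S\ref{lower-bound}. The pieces for the gluing are described in \S\ref{pieces} and assembled in \S\ref{gluing}.

\subsection{Remarks}

The constant $c$ comes from a compactness argument and is not explicit. We do not know whether $c/K$ can be replaced by an absolute constant. A related effect appears in Biquard's desingularisations \cite{Biquard-nondeg}, where non-degeneracy holds when $R_+$ has rank two at the orbifold point.

The product of $g_\s$ with a hyperbolic manifold of the same Einstein constant is again unstable, so the conjecture also fails in all dimensions at least six. Our examples say nothing about its Ricci-flat case. They also leave open whether a compact Einstein 4-manifold with $\Lambda<0$ can fail to be locally rigid without being locally K\"ahler.

\section{The Einstein operator in dimension four}\label{operator}

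From now on we scale so that $\Lambda=-3$, and write $\Delta=-\nabla^*\nabla$. Let $\B=\delta+\frac12\diff\tr$ be the Bianchi operator. For every metric,
\begin{equation}\label{bianchi}
\B\Ric=0,\qquad \B\delta^*=\tfrac12(\nabla^*\nabla-\Ric),
\end{equation}
and when $\Ric=-3g$,
\begin{equation}\label{commute}
D_g=L-\delta^*\B,\qquad
\tr\circ L=(\tfrac12\nabla^*\nabla+3)\circ\tr,\qquad
\delta\circ L=\tfrac12(\nabla^*\nabla+3)\circ\delta .
\end{equation}
See \cite{Besse,Biquard} for these formulae. In particular $L$ preserves TT tensors. It also preserves the splitting into trace-free and pure trace parts, and $L\geq3$ on the latter.

\begin{lemma}\label{criteria}
Let $M$ be compact. If $\ker L=0$ then $g$ is locally rigid. If $Q(h)<0$ for some symmetric 2-tensor $h$, then $g$ is unstable.
\end{lemma}

\begin{proof}
Suppose $D_gh=0$. By \eqref{bianchi}, $\B\delta^*$ is invertible, so $\B(h-\delta^*\omega)=0$ for some 1-form $\omega$. Now $\delta^*\omega$ is a Lie derivative of $g$, and so lies in $\ker D_g$. Hence $L(h-\delta^*\omega)=0$, which gives the first claim. For the second, $L$ has an eigentensor with negative eigenvalue. By \eqref{commute} its trace and divergence vanish.
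\end{proof}

Identify $S^2_0T^*M$ isometrically with $\Lambda^-\otimes\Lambda^+$, and let $A$ be the Levi-Civita connection on $\Lambda^+$. Write $\diff_-$ for the anti-self-dual part of $\diff_A$ on $\Lambda^+$-valued 1-forms. Put $N=-R_+$, acting on $h$ through the factor $\Lambda^+$.

\begin{proposition}[{\cite[(4.6)]{BR}; see also \cite[\S1]{BO}}]
On the trace-free tensors of an Einstein 4-manifold, $L=\diff_-\diff_-^*+N$.
\end{proposition}

As $h$ is anti-self-dual, $|\diff_-^*h|=|\diff_Ah|$. So for trace-free $h$ of compact support,
\begin{equation}\label{weitzenbock}
Q(h)=\int_M|\diff_Ah|^2+\langle Nh,h\rangle .
\end{equation}
Comparing with the definition of $L$ gives, for the same $h$,
\begin{equation}\label{garding}
\int_M|\nabla h|^2\leq\int_M2|\diff_Ah|^2+C|\Rm|\,|h|^2 .
\end{equation}

Write $n_i=-\lambda_i$, so that $n_1\geq n_2\geq n_3$ and $n_1+n_2+n_3=3$, and set
\[
\sigma=n_1n_2+n_1n_3+n_2n_3=\tfrac12\left(9-\tr N^2\right),\qquad G=N^2-3N .
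\]
Both are smooth, and $\sigma\leq3$. The self-dual Weyl tensor of an Einstein metric of scalar curvature $-12$ satisfies $\Delta W_+=-6W_+-6W_+^2+2\tr(W_+^2)\Id$ \cite{Derdzinski}. Substituting $W_+=\Id-N$, this becomes
\begin{equation}\label{laplace-N}
\Delta N=6G+4\sigma\Id .
\end{equation}

\section{A lower bound for the Einstein operator}\label{lower-bound}

In this section $M$ is compact, $C$ denotes an absolute constant, and we assume that $\lambda_3\leq\frac14|\lambda_2|$. This forces $n_2\geq0$ and $-\frac14n_2\leq n_3\leq n_2$, and so $1\leq n_1\leq3$. From $\sigma=n_1n_2+n_3(n_1+n_2)$ we get
\begin{equation}\label{sigma-size}
\tfrac12n_2\leq\sigma\leq9n_2 .
\end{equation}
The eigenvalues of $G$ are $n_i(n_i-3)$, and $n_1-3=-(n_2+n_3)$. Therefore $|G|\leq C\sigma$.

\subsection{A gradient estimate for $R_+$}

We use two standard consequences of Moser iteration on a complete 4-manifold with $\Ric\geq-3g$ \cite{SC}. Let $f\geq0$. If $|\Delta f|\leq Cf$, then $\sup f\leq C'\inf f$ on every ball of radius~2. If $\Delta f\geq-Cf$, then $f(x)$ is at most $C'$ times the mean of $f$ over the unit ball about $x$. In both statements $C'$ depends only on $C$.

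\begin{proposition}\label{gradient}
We have $|\nabla N|\leq C\sigma$. Moreover, either $\sigma>0$ everywhere, or $\sigma\equiv0$ and $g$ is K\"ahler on a cover of degree at most two.
\end{proposition}

\begin{proof}
By \eqref{laplace-N}, $|\Delta N|\leq C\sigma$. Since $\Delta\sigma=-|\nabla N|^2-\langle N,\Delta N\rangle$, it follows that
\begin{equation}\label{laplace-sigma}
\left|\Delta\sigma+|\nabla N|^2\right|\leq C\sigma .
\end{equation}
Next differentiate \eqref{laplace-N}. Commuting $\nabla$ with $\Delta$ on $N$ involves only $\Ric$, the curvature $F_A$ of $\Lambda^+$, and $\nabla F_A$. Because $g$ is Einstein, $F_A$ is given by $R_+$. So $W_-$ does not appear, and
\begin{equation}\label{laplace-grad}
|\Delta\nabla N|\leq C|\nabla N| .
\end{equation}
Choose $C_1>0$ with $\Delta|\nabla N|^2\geq-C_1|\nabla N|^2$ and $\Delta\sigma\leq C_1\sigma-|\nabla N|^2$. Then $u=|\nabla N|^2-2C_1\sigma$ satisfies $\Delta u\geq C_1u$. By the maximum principle $u\leq0$, that is,
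\begin{equation}\label{weak-gradient}
|\nabla N|^2\leq C\sigma .
\end{equation}
Hence $|\Delta\sigma|\leq C\sigma$, and the Harnack inequality applies to $\sigma$. In particular $\sigma$ is positive or vanishes identically. In the second case $N$ is parallel, with eigenvalues $3,0,0$. The eigenline of $3$ has a parallel unit section on a cover of degree at most two, and this gives a K\"ahler form.

To improve \eqref{weak-gradient}, we claim that
\begin{equation}\label{N-by-G}
|\nabla N|\leq C(|\nabla G|+\sigma).
\end{equation}
Where $n_2\geq1$, this follows from \eqref{sigma-size} and \eqref{weak-gradient}. At a point where $n_2\leq1$, take an orthonormal eigenbasis $\Sigma_1,\Sigma_2,\Sigma_3$ of $N$. The components of $\nabla N$ in this basis are 1-forms $T^{ij}=T^{ji}$. The Bianchi identity $\diff_AF_A=0$ and the constancy of $\tr N$ say that
\[
\sum_jT^{ij}\wedge\Sigma_j=0\quad(i=1,2,3),\qquad T^{11}+T^{22}+T^{33}=0 .
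\]
Wedging with $\Sigma_1$ is a conformal isomorphism $\Lambda^1\to\Lambda^3$. So the equations for $i=2,3$, together with the trace condition, bound every $T^{ij}$ in terms of $T^{22}$, $T^{23}$ and $T^{33}$. The components of $\nabla G$ are $(n_i+n_j-3)T^{ij}$, and $n_i+n_j-3\leq-1$ for $i,j\in\{2,3\}$. This proves \eqref{N-by-G}.

Finally, $|\Delta G|\leq C(|\Delta N|+|\nabla N|^2)\leq C\sigma$. Fix $x\in M$. By the Harnack inequality, $|G|$ and $|\Delta G|$ are at most $C\sigma(x)$ on $B_2(x)$. Integrating by parts against a Lipschitz cut-off, and using \eqref{N-by-G} and the Bishop--Gromov inequality, we find
\[
\int_{B_1(x)}|\nabla N|^2\leq C\sigma(x)^2\vol B_2(x)\leq C\sigma(x)^2\vol B_1(x).
\]
The mean value inequality for $|\nabla N|^2$ now gives $|\nabla N|(x)\leq C\sigma(x)$.
\end{proof}

\subsection{An estimate at the scale of the curvature}

Write a trace-free tensor as $h=\sum h^i\otimes\Sigma_i$ in an orthonormal eigenbasis of $N$, and define
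\[
\E(h)=|\diff_Ah|^2+\sum_i|n_i|\,|h^i|^2 .
\]
This is the integrand of \eqref{weitzenbock}, with $n_3$ replaced by $|n_3|$. For $s>0$ and a function $f$ on $M$, let $\A_sf(x)$ be the mean of $f\circ\exp_x$ over the Euclidean ball of radius $s$ in $T_xM$. The geodesic flow preserves the Liouville measure, and so
\begin{equation}\label{liouville}
\int_M\A_sf=\int_Mf .
\end{equation}
Using these averages avoids any assumption on the injectivity radius.

Suppose that $k\geq4$ and
\begin{equation}\label{k-hypothesis}
|W_-|\leq3k,\qquad\lambda_3\leq|\lambda_2|/k .
\end{equation}
Put $\ell=\rho k^{-1/2}$, where the absolute constant $\rho>0$ is small enough that $\ell^{-2}g$ has $|\Rm|\leq1/100$.

\begin{proposition}\label{local}
There is an absolute constant $k_0\geq4$ such that, if \eqref{k-hypothesis} holds with $k\geq k_0$, then every trace-free $h$ satisfies
\[
\A_\ell(\sigma|h|^2)\leq\tfrac12\A_{2\ell}(\sigma|h|^2)+k_0k\,\A_{2\ell}(\E(h))
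\]
at every point of $M$.
\end{proposition}

\begin{proof}
Suppose the claim fails for $k_0=j$, for every integer $j\geq4$. This gives manifolds $(M_j,g_j)$, numbers $k_j\geq j$, scales $\ell_j\to0$, tensors $h_j$ and points $x_j$ at which the inequality is false. By Proposition~\ref{gradient}, $\sigma>0$ on $M_j$. Put $\sigma_j=\sigma(x_j)$. We pass to subsequences without comment.

\medskip\noindent\emph{Step 1: taking a limit.}
Pull everything back to the ball $B_4\subset\R^4$ by the local diffeomorphism $v\mapsto\exp_{x_j}(\ell_jv)$. The rescaled metrics $\ell_j^{-2}g_j$ are Einstein with bounded curvature, so all derivatives of their curvature are bounded. As they are written in normal coordinates, they converge smoothly on $B_3$. We regard tensors as vector-valued functions by taking components in radially parallel $g_j$-orthonormal frames. The operators of the rescaled metrics are then
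\[
\widetilde\nabla=\ell_j\nabla,\qquad\widetilde\diff_A=\ell_j\diff_A,\qquad\widetilde\Delta=\ell_j^2\Delta,
\]
and their coefficients converge smoothly. Integrals below use Euclidean measure. By Proposition~\ref{gradient}, on $B_3$,
\begin{equation}\label{slow}
\sigma/\sigma_j\to1\ \text{ uniformly},\qquad|\widetilde\nabla N|\leq C\ell_j\sigma_j .
\end{equation}

Scale $h_j$ so that $\A_{2\ell_j}(\sigma|h_j|^2)(x_j)=\sigma_j$. Then $\A_{\ell_j}(\sigma|h_j|^2)(x_j)\leq16\sigma_j$, and the failure of the inequality gives
\begin{equation}\label{small-energy}
\int_{B_2}|h_j|^2\leq C,\qquad\int_{B_1}|h_j|^2\geq C^{-1},\qquad\int_{B_2}\E(h_j)=o(\sigma_j\ell_j^2).
\end{equation}
In particular $\|\widetilde\diff_Ah_j\|_{L^2(B_2)}=o(\ell_j^2)$. Applying \eqref{garding} to a cut-off of $h_j$ shows that $h_j$ is bounded in $H^1(B_1)$. So $h_j$ converges in $L^2(B_1)$ to some $h_\infty\neq0$. The limit is closed for the limiting connection, and hence smooth, because $\diff_-\diff_-^*$ is elliptic.

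\medskip\noindent\emph{Step 2: the eigenvector of $n_3$.}
We have $\E(h)\geq|n_3||h|^2$, and by \eqref{slow} the oscillation of $n_3$ on $B_3$ is $O(\ell_j\sigma_j)$. So \eqref{small-energy} implies that $n_3/\sigma_j\to0$ uniformly. By \eqref{sigma-size}, $n_2-n_3\geq\sigma_j/10$ for large $j$. There is therefore a smooth unit eigenvector $e_j$ for $n_3$ on $B_3$. Let $\pi$ be the projection onto $e_j^\perp$, and put
\[
\alpha_j=\nabla e_j=-\big((N-n_3)|_{e_j^\perp}\big)^{-1}\pi\big((\nabla N)e_j\big).
\]
By Proposition~\ref{gradient}, $|\alpha_j|\leq C$. Interior elliptic estimates for the rescaled metric, applied to \eqref{laplace-grad}, give $|\widetilde\nabla\nabla N|\leq C\sigma_j$ on $B_2$. With \eqref{slow} and the lower bound on $n_2-n_3$, this shows that the $\alpha_j$ are uniformly Lipschitz on $B_2$. Thus $e_j\to e_\infty$ and $\alpha_j\to\alpha_\infty$ uniformly there.

Write $h_j=\Omega_j\otimes e_j+h_j'$, with $h_j'$ a section of $\Lambda^-\otimes e_j^\perp$. Since $n_1\geq n_2\geq\sigma/9$, \eqref{small-energy} gives
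\begin{equation}\label{split}
\|h_j'\|_{L^2(B_1)}=o(\ell_j),\qquad\int_{B_1}|n_3|\,|\Omega_j|^2=o(\sigma_j\ell_j^2).
\end{equation}
It follows that $\Omega_j\to\Omega_\infty$ in $L^2(B_1)$, with $h_\infty=\Omega_\infty\otimes e_\infty$. So $\Omega_\infty$ is continuous, and $U=\{\Omega_\infty\neq0\}\subset B_1$ is open and non-empty.

Differentiating $\langle h_j',e_j\rangle=0$ shows that the $e_j$-component of $\widetilde\diff_Ah_j'$ is $O(\ell_j|h_j'|)$. Therefore
\[
\ell_j^{-1}\pi\big(\widetilde\diff_Ah_j\big)=\Omega_j\wedge\alpha_j+\widetilde\diff_A\big(\ell_j^{-1}h_j'\big)+O(|h_j'|).
\]
The left side and the last term tend to zero in $L^2(B_1)$. By \eqref{split}, the second term on the right tends to zero as a distribution. Hence $\Omega_\infty\wedge\alpha_\infty=0$. Wedging with a non-zero anti-self-dual form is injective on 1-forms, so $\alpha_\infty=0$ on $U$.

\medskip\noindent\emph{Step 3: the Laplacian of $n_3$.}
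We have $\nabla n_3=\langle(\nabla N)e_j,e_j\rangle$. Differentiating again and using \eqref{laplace-N},
\[
\Delta n_3=6n_3^2-18n_3+4\sigma+2\langle(\nabla N)e_j,\alpha_j\rangle .
\]
Put $p_j=n_3/(\sigma_j\ell_j^2)$, so that $\widetilde\Delta p_j=\sigma_j^{-1}\Delta n_3$. By Step~2 and the bound $|\nabla N|\leq C\sigma_j$,
\begin{equation}\label{four}
\widetilde\Delta p_j\to4\quad\text{uniformly on }U .
\end{equation}
By \eqref{k-hypothesis}, $n_3\geq-n_2/k_j\geq-C\sigma_j\ell_j^2$, and so $p_j\geq-C$. Fix a ball $B'$ with closure in $U$. By \eqref{split}, $\int|p_j||\Omega_j|^2\to0$, so $p_j\to0$ in measure on $B'$. The inhomogeneous Harnack inequality for $p_j+C$ then shows that $p_j$ is uniformly bounded on a smaller ball $B''$. Consequently $p_j\to0$ in $L^1(B'')$, and $\widetilde\Delta p_j\to0$ there as a distribution. This contradicts \eqref{four}.
\end{proof}

\subsection{The proof of Theorem~\ref{rigidity}}

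Take $c=1/(16k_0^2)$ and $k=k_0K$. Then \eqref{hypothesis} implies \eqref{k-hypothesis}. Integrating Proposition~\ref{local} over $M$ and using \eqref{liouville} gives
\[
\int_M\E(h)\geq\frac1{2k_0^2K}\int_M\sigma|h|^2=\frac{8c}K\int_M\sigma|h|^2 .
\]
Only $n_3$ can be negative, and $n_3\geq-cn_2/K\geq-2c\sigma/K$. So by \eqref{weitzenbock},
\[
Q(h)\geq\int_M\E(h)-\frac{4c}K\int_M\sigma|h|^2\geq\frac{4c}K\int_M\sigma|h|^2 .
\]
With \eqref{sigma-size} this proves \eqref{gap}, and in particular $g$ is semistable. By Proposition~\ref{gradient}, either $g$ is K\"ahler up to a double cover, or $\sigma>0$. In the second case $L$ is positive on trace-free tensors, as it is on pure trace ones. So $g$ is strictly stable, and it is locally rigid by Lemma~\ref{criteria}.\qed

\section{Black holes and hyperbolic tubes}\label{pieces}

\subsection{The AdS--Schwarzschild metrics}

Consider metrics of the form
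\begin{equation}\label{ansatz}
V(r)\,\diff\tau^2+\frac{\diff r^2}{V(r)}+r^2g_{S^2},\qquad\tau\in\R/\beta\Z .
\end{equation}
Taking $V=1+r^2$ and $r\geq0$ gives the hyperbolic metric $g_0$ on $S^1\times\R^3$, with a closed geodesic of length $\beta$ at $r=0$. For $a>0$, take instead
\[
V=1+r^2-\frac{2m}r,\qquad2m=a+a^3,\qquad r\geq a .
\]
This defines a smooth complete Einstein metric $g_a$ on $\R^2\times S^2$, with $\Lambda=-3$, provided that
\[
\beta=\frac{4\pi}{V'(a)}=\frac{4\pi a}{1+3a^2}.
\]
Near $r=a$, a smooth coordinate on $\R^2$ is $z=\sqrt{r-a}\,e^{2\pi i\tau/\beta}$. In this coordinate $g_a$ depends smoothly on $a$.

Each $\beta<2\pi/\sqrt3$ arises from exactly two values $a_\s<1/\sqrt3<a_\bigL$, and $a_\s a_\bigL=1/3$. As $\beta\to0$ we have $a_\bigL\to\infty$. As $\beta\to2\pi/\sqrt3$, both values tend to $1/\sqrt3$.

The metric $g_a$ has bounded geometry. As $r\to\infty$, the difference $g_a-g_0$ and all its covariant derivatives are $O(r^{-3})$. The $(\tau,r)$-plane and the planes tangent to $S^2$ have sectional curvature $-1+2m/r^3$, and the mixed planes have curvature $-1-m/r^3$. Both $R_+$ and $R_-$ have eigenvalues
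\begin{equation}\label{bh-curvature}
\lambda_1=\lambda_2=-1-\frac m{r^3},\qquad\lambda_3=-1+\frac{2m}{r^3}.
\end{equation}
The functions $\lambda_3$ and $\lambda_3/|\lambda_2|$ are largest at $r=a$, where
\begin{equation}\label{horizon}
\lambda_3=\frac1{a^2},\qquad\frac{\lambda_3}{|\lambda_2|}=\frac2{1+3a^2}.
\end{equation}

\begin{theorem}[{Chru\'sciel--Delay--Klinger \cite[Theorem 1.1]{CDK}}]\label{nondegenerate}
If $a\neq1/\sqrt3$, the Einstein operator of $g_a$ has no kernel in $L^2$.
\end{theorem}

By \eqref{weitzenbock} and \eqref{bh-curvature}, $Q(h)\geq\frac12\|h\|^2_{L^2}$ for $h$ supported outside a large compact set. So $0$ is not in the essential spectrum of $L$. When $a\neq1/\sqrt3$, Theorem~\ref{nondegenerate} then shows that $L$ is invertible, and elliptic estimates give
\begin{equation}\label{bh-estimate}
\|h\|_{H^2}\leq C_a\|Lh\|_{L^2}.
\end{equation}

\subsection{The negative mode}

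\begin{proposition}\label{negative-mode}
If $a<1/\sqrt3$, then $g_a$ admits a compactly supported $h$ with $Q(h)<0$.
\end{proposition}

\begin{proof}
Use the orthonormal frame adapted to \eqref{ansatz}, with the $\tau$ and $r$ directions first. A trace-free tensor which is invariant under $\mathrm O(2)\times\mathrm O(3)$ has the form
\[
h=\diag(2f-\psi,\ \psi,\ -f,\ -f)
\]
for functions $f$ and $\psi$ of $r$. It is divergence-free when $\psi'+\frac{V'}V(\psi-f)+\frac2r(\psi+f)=0$, that is, when
\begin{equation}\label{tt-ode}
(r^2V\psi)'=(6m-2r)f .
\end{equation}
Since $V(a)=0$, a smooth invariant TT tensor is determined by $f$. One solution of \eqref{tt-ode} is $f=\psi=r^{-4}$; call this tensor $h_*$. Let $h$ be the solution
\[
f=r^{-3},\qquad\psi=\frac1{r^2V}\left(\frac2r-\frac{3m}{r^2}-\kappa\right),\qquad\kappa=\frac2a-\frac{3m}{a^2}=\frac{1-3a^2}{2a}.
\]
Here $\psi$ is smooth up to $r=a$, and \eqref{tt-ode} gives $\psi(a)=f(a)$. So $h$ is a smooth tensor on $\R^2\times S^2$. It is $O(r^{-3})$, as are its derivatives.

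The third diagonal entry of $\Delta h$ is $-\Delta f+2Vr^{-2}(\psi+f)$, and that of $\mathring Rh$ is $-(1+4mr^{-3})f$. Also $\Delta f=r^{-2}(r^2Vf')'=6r^{-5}-18mr^{-6}$. The third entry of $Lh$ is therefore
\[
(3r^{-5}-9mr^{-6})-(2r^{-5}-3mr^{-6}-\kappa r^{-4})-(r^{-3}+r^{-5}-2mr^{-6})+(r^{-3}+4mr^{-6}),
\]
which equals $\kappa r^{-4}$. But $Lh$ is a smooth invariant TT tensor, so $Lh=-\kappa h_*$. Since $\langle h_*,h\rangle=4r^{-7}$,
\[
Q(h)=-4\pi\beta\kappa\int_a^\infty4r^{-5}\,\diff r=-\frac{4\pi\beta\kappa}{a^4}.
\]
This is negative for $a<1/\sqrt3$. As $h\in H^2$, it remains negative after cutting off $h$ at a large radius.
\end{proof}

\subsection{Hyperbolic manifolds containing wide tubes}

\begin{proposition}\label{tubes}
For a dense set of $\beta\in(0,\infty)$ there is a sequence of compact oriented hyperbolic 4-manifolds $Z_j$, with injectivity radius bounded below, such that $Z_j$ contains an isometric copy of the tube $\{r\leq r_j\}\subset(S^1\times\R^3,g_0)$, where $r_j\to\infty$.
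\end{proposition}

\begin{proof}
We follow \cite{Agol,BT}. Let $\mathcal O=\Z[\sqrt2]$, and let $(\cdot,\cdot)$ be the bilinear form of $-\sqrt2x_0^2+x_1^2+\dots+x_4^2$. Its Galois conjugate is positive definite. The group $\Gamma$ of $\mathcal O$-points of $\SO_0(4,1)$ for this form acts properly and cocompactly on $H^4$ \cite{BHC}. Let $\Gamma_j$ be the kernel of reduction modulo $j$. Only finitely many conjugacy classes in $\Gamma$ move some point by less than a given distance, and each non-trivial class meets only finitely many $\Gamma_j$. So for large $j$, the quotient $X_j=H^4/\Gamma_j$ is a compact oriented manifold, and its injectivity radius tends to infinity.

Choose spacelike $u_1,u_2\in\mathcal O^5$ whose orthogonal hyperplanes $H_1,H_2\subset H^4$ are at a positive distance $d$, given by
\[
\cosh d=\frac{|(u_1,u_2)|}{\sqrt{(u_1,u_1)(u_2,u_2)}}.
\]
Since $\mathbb Q(\sqrt2)$ is dense in $\R$, the possible values of $\beta=2d$ are dense.

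For $\gamma\in\Gamma_j$ and $i,l\in\{1,2\}$, the number $\xi=(\gamma u_i,u_l)-(u_i,u_l)$ lies in $j\mathcal O$. Its conjugate is bounded independently of $\gamma$ and $j$, by the Cauchy--Schwarz inequality for the conjugate form. Taking norms, either $\xi=0$ or $|\xi|\geq j^2/C$. If $i=l$ and $\xi=0$, the equality case of Cauchy--Schwarz gives $\gamma u_i=u_i$. Thus there are $d_j\to\infty$ such that, for large $j$:
\begin{itemize}
\item distinct $\Gamma_j$-translates of the same $H_i$ are at distance at least $d_j$;
\item a translate of $H_1$ and a translate of $H_2$ are at distance $d$ or at least $d_j$.
\end{itemize}
The translates therefore project to a compact embedded totally geodesic hypersurface in $X_j$. Cut $X_j$ along it. Let $Y_j$ be the component containing the image of the common perpendicular of $H_1$ and $H_2$, and let $Z_j$ be the double of $Y_j$.

A ball about the midpoint of this perpendicular, of radius tending to infinity with $j$, embeds in $X_j$ and meets no translates other than $H_1$ and $H_2$. In Fermi coordinates about the perpendicular, the metric of $H^4$ is \eqref{ansatz} with $V=1+r^2$ and $\tau\in\R$, and the two hyperplanes are $\tau=0$ and $\tau=d$. So $Y_j$ contains the slab $\{0\leq\tau\leq d,\ r\leq r_j\}$, with $r_j\to\infty$. Its double is the required tube.

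Finally, a closed geodesic in $Z_j$ either stays in one copy of $Y_j$, in which case it gives a closed geodesic of $X_j$, or contains an arc which lifts to a segment joining two distinct translates. For large $j$, its length is at least $d$ in both cases.
\end{proof}

\section{The construction of unstable Einstein metrics}\label{gluing}

Fix $\beta<2\pi/\sqrt3$ as in Proposition~\ref{tubes}, and let $a$ be $a_\s$ or $a_\bigL$. In this section constants may depend on $\beta$, but not on $j$.

\subsection{The approximate solutions}

Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Remove the tube from $Z_j$, and replace it by the region $a\leq r\leq r_j$ of $\R^2\times S^2$, with the metric \eqref{ansatz} given by
\begin{equation}\label{glued-V}
V=1+r^2-\frac{2m}r\,\chi(r/r_j).
\end{equation}
We attach it using the coordinates $(r,\tau)$ and the identity of $S^2$. For large $j$, the result is a compact oriented Riemannian manifold $(M_j,g_j)$. The diffeomorphism type of $M_j$ is the same for $a_\s$ and $a_\bigL$.

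The injectivity radius of $g_j$ is bounded below, and its curvature and each derivative of its curvature are bounded, uniformly in $j$. So the Sobolev embeddings, multiplication theorems and elliptic estimates used below hold with uniform constants.

The error $E_j=\Ric(g_j)+3g_j$ is supported in $\{r_j/4\leq r\leq r_j/2\}$. There it is $O(r_j^{-3})$, together with its derivatives. This region has volume $O(r_j^3)$, and so
\begin{equation}\label{error}
\|E_j\|_{H^3}\leq Cr_j^{-3/2}.
\end{equation}

Write $L_j=\frac12\nabla^*\nabla-\mathring R$ for the operator defined by $g_j$.

\begin{lemma}\label{invertible}
For large $j$, we have $\|h\|_{H^2}\leq C\|L_jh\|_{L^2}$ for all $h$. Consequently $L_j\colon H^5\to H^3$ has a uniformly bounded inverse.
\end{lemma}

\begin{proof}
Let $\phi=\chi(\log r/\log r_j)$, extended by zero outside the glued region. Then $|\nabla\phi|+|\nabla^2\phi|\leq C/\log r_j$. The tensor $\phi h$ is supported in $\{r\leq r_j^{1/2}\}$, where $g_j=g_a$, so \eqref{bh-estimate} applies to it. The tensor $(1-\phi)h$ vanishes on $\{r\leq r_j^{1/4}\}$, and can be viewed as a tensor on $Z_j$. On its support, $g_j$ differs from the hyperbolic metric by $o(1)$ in $C^2$. The hyperbolic metric has $L\geq1$, by \eqref{weitzenbock}, and so satisfies a uniform estimate of the form \eqref{bh-estimate}. Adding the two estimates,
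\begin{align*}
\|h\|_{H^2}&\leq C\|L_j(\phi h)\|_{L^2}+C\|L_j((1-\phi)h)\|_{L^2}+o(1)\|h\|_{H^2}\\
&\leq C\|L_jh\|_{L^2}+o(1)\|h\|_{H^2}.
\end{align*}
This proves the first claim. The second follows because $L_j$ is elliptic and self-adjoint.
\end{proof}

\subsection{Perturbing to an Einstein metric}

\begin{proposition}\label{perturb}
For large $j$ there is a locally rigid Einstein metric $\widehat g_j=g_j+h_j$ on $M_j$, with $\Lambda=-3$ and
\[
\|h_j\|_{C^2}\leq C\|h_j\|_{H^5}\leq Cr_j^{-3/2}.
\]
\end{proposition}

\begin{proof}
We work in Bianchi gauge, as in \cite{Biquard,Anderson}. For $g=g_j+h$, set
\[
\Phi(h)=\Ric(g)+3g+\delta_g^*\B_{g_j}h .
\]
The formula for the linearisation of $\Ric$ gives
\[
\Phi(h)=E_j+L_jh+\tfrac12(E_j\circ h+h\circ E_j)+P_j(h).
\]
Here $P_j(h)$ is a sum of terms of type $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$, with coefficients depending smoothly on $h$. In dimension four $H^3$ is an algebra. So, for $h$ and $h'$ in a fixed small ball of $H^5$,
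\[
\|P_j(h)-P_j(h')\|_{H^3}\leq C(\|h\|_{H^5}+\|h'\|_{H^5})\|h-h'\|_{H^5}.
\]
By \eqref{error} and Lemma~\ref{invertible}, the map $h\mapsto h-L_j^{-1}\Phi(h)$ is a contraction of a ball of radius $Cr_j^{-3/2}$ in $H^5$. Its fixed point $h_j$ solves $\Phi(h_j)=0$. Since $H^5\subset C^{2,1/2}$, it is smooth by elliptic regularity.

Put $\omega=\B_{g_j}h_j$, and apply the Bianchi operator of $\widehat g_j$ to $\Phi(h_j)=0$. By \eqref{bianchi}, $(\nabla^*\nabla-\Ric)\omega=0$ for the metric $\widehat g_j$. This metric is $C^2$-close to $g_j$, so its Ricci curvature is negative. Hence $\omega=0$ and $\widehat g_j$ is Einstein.

The Einstein operator of $\widehat g_j$ differs from $L_j$ by $o(1)$, as a map $H^2\to L^2$. It is therefore injective by Lemma~\ref{invertible}, and $\widehat g_j$ is locally rigid by Lemma~\ref{criteria}.
\end{proof}

\begin{lemma}\label{volume}
As $j\to\infty$, we have $\vol(M_j,\widehat g_j)=\vol(Z_j)+\frac{2\pi\beta}3(a-a^3)+o(1)$.
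\end{lemma}

\begin{proof}
Let $I(g)=\int(s_g+6)\,\diff\!\vol_g$, where $s_g$ is the scalar curvature. If $\Ric(g)=-3g$, then $I(g)=-6\vol(g)$. The gradient of $I$ is $-E+\frac12(\tr E)g$, where $E=\Ric(g)+3g$. Along the segment from $g_j$ to $\widehat g_j$, this has $L^2$-norm $O(r_j^{-3/2})$, as does $h_j$. So $I(\widehat g_j)=I(g_j)+o(1)$.

The metric \eqref{ansatz} has scalar curvature $r^{-2}(2-(r^2V)'')$. For \eqref{glued-V}, this equals $-12+2mr^{-2}(r\chi(r/r_j))''$. The glued region thus contributes $4\pi\beta(-2r_j^3+2a^3-2m)$ to $I(g_j)$, whereas the hyperbolic tube contributes $4\pi\beta(-2r_j^3)$ to $I(Z_j)$. Therefore $I(g_j)=-6\vol(Z_j)+4\pi\beta(a^3-a)$, and the result follows.
\end{proof}

\subsection{The proof of Theorem~\ref{examples}}

Let $M=M_j$, with $j$ large. Let $g_\s$ and $g_\bigL$ be the locally rigid Einstein metrics which Proposition~\ref{perturb} provides for $a=a_\s$ and $a=a_\bigL$.

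The test tensor of Proposition~\ref{negative-mode} can be regarded as a tensor on $M_j$. On its support, $g_\s\to g_{a_\s}$ in $C^2$ as $j\to\infty$. So $Q$ is negative on it for large $j$, and $g_\s$ is unstable by Lemma~\ref{criteria}. By Lemma~\ref{volume} and the relation $a_\s a_\bigL=1/3$,
\[
\vol(M,g_\s)-\vol(M,g_\bigL)\longrightarrow\frac{2\pi\beta}3(a_\bigL-a_\s)^3>0 .
\]

It remains to check the two additional statements. Up to an error which tends to zero uniformly, the eigenvalues of $R_\pm$ for $\widehat g_j$ are given by \eqref{bh-curvature} on $\{r\leq r_j/4\}$, and equal $-1$ elsewhere.

For part~1, choose $\beta$ so small that $a_\bigL\geq1$ and $a_\bigL^{-2}<\min(\varepsilon,c/3)$. Then $m/r^3\leq1$, so $g_\bigL$ has $K\leq2$ for large $j$. Also $|\lambda_2|\geq1-o(1)$. By \eqref{horizon}, the largest eigenvalue of each of $R_\pm$ has maximum $a_\bigL^{-2}+o(1)$. So $g_\bigL$ has all the stated properties.

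For part~2, choose $\beta$ close to $2\pi/\sqrt3$. Then $2/(1+3a_\s^2)$ is close to $1$, and the curvature claims follow from \eqref{bh-curvature} and \eqref{horizon}. Identify the two versions of $M_j$ by the map $r\mapsto r+(a_\bigL-a_\s)\chi(r/8)$, which preserves the coordinate $z$ near the horizon and is the identity for $r\geq4$. The two approximate metrics then differ by at most $C(a_\bigL-a_\s)$ in $C^2$, where $C$ is independent of $j$ and of $\beta$ near $2\pi/\sqrt3$. Fix $\beta$ so that this is less than $\varepsilon/2$, and then take $j$ large.\qed

\end{document}
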